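\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{subsection}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\on}{\operatorname}
\newcommand{\ol}{\overline}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\K}{\mathbb K}
\newcommand{\hh}{\mathfrak h}
\newcommand{\hn}{\widehat h}
\newcommand{\scL}{\mathscr L}

\title[Higher Inflection Points and a Gap Principle]{Uniform Bounds for Higher Inflection Points \\ and a Gap Principle for Multiples of Curves}
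\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a complete linear system on a smooth curve of genus $g$ in characteristic zero has at most $N(g)$ inflection points of weight at least $2$, whatever its degree. This follows from our main theorem, a gap principle that is uniform in moduli. Let a curve $C$ generate an abelian variety $A$ over $\Qb$, and let $W\subset A$ have codimension at least $2$. We prove that for each $m\geq m_0$, all but $N$ points $p\in C$ satisfy $\hn(mp-w)>c\,m^2$ for every $w\in W$. The constants depend only on the dimension and the degrees, and $c$ may be multiplied by $\max\{1,h_{\mathrm{Fal}}(A)\}$ if $W$ contains no coset of positive dimension. The main step is a lower bound for the height of a sum $[m]C+Z$, which we obtain by dividing the cycle $Z$ by $m$ in an Albanese variety and computing a curvature form.
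\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A nonspecial line bundle with $m$ independent sections on a smooth curve of genus $g$ has $gm^2$ inflection points, counted by weight. This paper answers the following question about them:
\begin{equation*}
\text{\emph{How many of these points can have weight greater than $1$?}}
\end{equation*}
We show that their number is bounded in terms of $g$ alone. The bound is a special case of a much stronger statement about N\'eron--Tate heights, which is our main result.

\subsection{Motivations}

The question belongs to two subjects. The first is the enumerative geometry of inflection points. In~\cite{PS}, A.~Patel and A.~Swaminathan count weight-$2$ inflection points in $1$-parameter families of curves and measure how many of them a singular fiber absorbs. Their counts grow like $m^4$. Such a count does not reveal how many of the points can lie on one fiber, and the Pl\"ucker formula gives only the bound $gm^2/2$. Work on a fixed curve as $m$ grows, such as that of A.~Neeman~\cite{Ne} and of J.~Silverman and J.~Voloch~\cite{SV}, treats the distribution and recurrence of inflection points. A bound independent of $m$ and of the curve cannot be elementary. Indeed, if $g\geq 2$, every $p$ with $\scL\simeq\mathscr O((m+g-1)p)$ has weight at least $2$ for $\scL$, and to bound the number of these points is to prove the uniform Manin--Mumford theorem.

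The second subject is the theory of unlikely intersections. A point has weight at least $2$ exactly when a certain multiple of it lies on a subvariety of codimension $2$ in the Jacobian (Lemma~\ref{lem-weight}). A.~Levin asked, for tori, when a multiple of a point on one curve can lie on another curve (see~\cite{BH}). F.~Barroero, G.~Dill, and L.~K\"uhne~\cite{BDK} recently settled the abelian version by proving a lower bound of order $m^2$ for $\hn(mx-y)$, where $x$ and $y$ lie on two fixed curves. A preprint of OpenAI~\cite{OA1} proves the Zilber--Pink conjecture in a fixed abelian variety. Both works combine the method of P.~Vojta~\cite{Vo} and G.~Faltings~\cite{Fa91} with an equidistribution argument, and their constants depend on the abelian variety. A height gap that is uniform in moduli is known when $mp$ is compared with a single \emph{point}. This is the ``new gap principle'' of V.~Dimitrov, Z.~Gao, and P.~Habegger~\cite{DGH} and K\"uhne~\cite{Ku}, extended by X.~Yuan~\cite{Yu21} and by Gao, T.~Ge, and K\"uhne~\cite{GGK}. We replace that point by an arbitrary subvariety of codimension at least $2$.

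\subsection{Overview of Main Results}

Let $A$ be an abelian variety over $\Qb$, and let $W\subset A$ be closed and nonempty. A curve $C\subset A$ \emph{generates} $A$ if $C-C$ does. Put
$$h_*(A,W)=\inf_B\,\max\{1,h_{\mathrm{Fal}}(A/B)\},$$
where $h_{\mathrm{Fal}}$ is the stable Faltings height and $B$ runs through the abelian subvarieties, including $0$, that have a translate in $W$. Thus $h_*(A,W)\geq 1$, and $h_*(A,W)=\max\{1,h_{\mathrm{Fal}}(A)\}$ if $W$ contains no coset of positive dimension. The degree of a closed set is the sum of the degrees of its components. We prove the following in \S~\ref{sec-gap} and \S~\ref{sec-height}:

\begin{theorem*}
For all $g$ and $\Delta$ there exist $c>0$, $N$, and $m_0$ with the following property. Let $A$ be an abelian variety of dimension $g$ over $\Qb$ with a symmetric ample line bundle $L$. Let $C$ be an irreducible curve generating $A$, and let $W\subset A$ be a closed subset of codimension at least $2$. Suppose that $A$, $C$, and $W$ have $L$-degree at most $\Delta$. Then for each $m\geq m_0$, at most $N$ points $p\in C(\Qb)$ satisfy
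\begin{equation}\label{eq-main}
\hn_L(mp-w)\leq c\,m^2\,h_*(A,W)\quad\text{for some }w\in W(\Qb).
\end{equation}
\end{theorem*}

The factor $m^2$ is optimal, as one sees by taking $W=\{0\}$. The codimension is also optimal, since $[m]C$ meets an ample divisor with intersection number of order $m^2$. In Theorem~\ref{thm-twist}, we apply the result to Jacobians:

\begin{theorem*}
For each $g\geq 2$ there exist $c>0$, $N$, and $m_0$ with the following property. Let $C$ be a smooth projective curve of genus $g$ over $\Qb$, and let $\scL$ be a line bundle of degree $m+g-1$ with $m\geq m_0$. Then at most $N$ points of $C$ have weight at least $2$ for $\scL\otimes P$ for some $P\in\on{Pic}^0(C)$ with $\hn(P)\leq c\,m^2$.
\end{theorem*}

Taking $P$ trivial answers the opening question (Corollary~\ref{cor-uniform}):

\begin{theorem*}
A complete linear system on a smooth projective curve of genus $g\geq2$ in characteristic zero has at most $N(g)$ inflection points of weight at least $2$.
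\end{theorem*}

A proof of the Zilber--Pink conjecture for mixed Shimura varieties was announced this month by L.~Alp\"oge and a collaborator, and one was released by OpenAI~\cite{OA2}; see~\cite[\S~1]{DO}. We do not use it. We expect that the case $mp=w$ of the main theorem, and hence the last theorem above, can also be extracted from that conjecture by an argument like that of M.~Stoll~\cite{St}. The conjecture concerns points lying on subgroups, however, and does not address the inequality~\eqref{eq-main}.

The proof has three steps. First, we reduce to points $p$ whose height is at most a multiple of that of $A$. Second, we show that an abundance of such points forces a variety $[m]C+Z$, with $Z\subset W$, to have small height. These steps adapt the strategy of~\cite{BDK,OA1} to a moving abelian variety. Third, we show that the height of $[m]C+Z$ is not small. When $A$ has bounded height, this is a form of the argument of E.~Ullmo~\cite{Ul} and S.~Zhang~\cite{Zh98}, again as in~\cite{BDK,OA1}. When $A$ has large height, one would like to use the Betti form as in~\cite{DGH}. The obstacle is that $Z$ is $m^2$ times higher than $A$, so that its contribution swamps the estimate. The new idea is to replace $Z$ by a non-effective cycle of low height, obtained by dividing by $m$ in the Albanese variety of a parameter space. We then find a curvature inequality that remains valid for non-effective cycles.

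In \S~\ref{sec-back}, we fix notation and state the results we use. In \S~\ref{sec-aux}, we study auxiliary sections. The first two steps occupy \S~\ref{sec-gap}, and the third occupies \S~\ref{sec-height}. The applications to inflection points are in \S~\ref{sec-app}, and \S~\ref{sec-open} lists some open problems.

\section{Background Material}\label{sec-back}

This section relates inflection points to the Jacobian, sets up a language for sequences of counterexamples, and recalls the arithmetic intersection theory that we need.

\subsection{Inflection Points}

Let $C$ be a smooth projective curve of genus $g\geq2$ over an algebraically closed field of characteristic zero, and let $\scL$ be a line bundle with $m=h^0(\scL)>0$. If $a_0<\dots<a_{m-1}$ are the orders of vanishing of its sections at $p$, the \emph{weight} of $p$ is $\sum(a_i-i)$. By the Pl\"ucker formula, the weights sum to $m\deg\scL+m(m-1)(g-1)$. This equals $gm^2$ when $\scL$ is nonspecial.

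\begin{lemma}\label{lem-weight}
Suppose that $\deg\scL=m+g-1\geq 2g-1$. Every point has weight at most $g^2$. A point $p$ has weight at least $2$ if and only if one of the line bundles
$$\scL(-(m+1)p),\qquad \omega_C\otimes\scL^{-1}((m-1)p),$$
both of degree $g-2$, has a nonzero section.
\end{lemma}
\begin{proof}
The numbers $a_i-i$ are nondecreasing and at most $g$, and they vanish for $i<m-g$ by Riemann--Roch. The weight is at least $2$ if and only if $a_{m-1}\geq m+1$ or $a_{m-2}\geq m-1$; these are the types (a) and (b) of~\cite{PS}. The second condition says that $h^0(\scL(-(m-1)p))\geq2$, and we apply Serre duality.
\end{proof}

\subsection{Sequences and Height Scales}\label{sec-scales}

Fix a nonprincipal ultrafilter on the positive integers. Limits, inequalities between sequences, and the symbols $O$, $o$, $\asymp$ all refer to it. A \emph{constant} is a number independent of the index, and $K$ denotes a positive constant that may change from line to line.

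Let $\K$ be the ultrapower of $\Qb$, an uncountable algebraically closed field. Varieties, morphisms, and line bundles over $\K$ correspond to sequences of such objects over $\Qb$ of bounded complexity. We suppress the index and compute heights, metrics, and intersection numbers termwise. In \S\S~\ref{sec-aux}--\ref{sec-height}, $m$ is a sequence of integers tending to infinity, and anything involving $m$ is formed termwise.

Let $h$ be the absolute logarithmic Weil height. For a sequence $H\geq1$, the elements of height $O(H)$ form an algebraically closed subfield $\K_{O(H)}\subset\K$. If $H\to\infty$, so do the elements of height $o(H)$, and we call this field $\K_{o(H)}$. Sums over the places $v$ of a number field $F$ carry the weights $n_v=[F_v:\mathbb Q_v]/[F:\mathbb Q]$. A system $(c_v)$ of nonnegative numbers is \emph{$H$-bounded} if $\sum n_vc_v=O(H)$.

Let $A$ be an abelian variety over $\K$ with a symmetric very ample line bundle. Embed the relevant coarse moduli space in projective space, and put
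$$\hh=1+h(\text{moduli point of }A),\qquad \K_0=\K_{O(\hh)}.$$
We have $h_{\mathrm{Fal}}(A)\leq K\hh$ (see~\cite[Ch.~V, \S~4]{FC}). The polarized variety $A$ has a model over $\K_0$, which we fix. All abelian subvarieties and quotients of powers of $A$ are then defined over $\K_0$.

Let $G$ be any abelian variety over $\K_0$, embedded by a symmetric line bundle $L$, and let $\ol L$ denote $L$ with its canonical metrics. The duplication formulas are defined over $\K_0$, so Tate's limiting argument shows that
\begin{equation}\label{eq-tate}
\sum_v n_v\sup\big|\log(\|\cdot\|_{v,\mathrm{can}}/\|\cdot\|_{v,\mathrm{std}})\big|=O(\hh),
\end{equation}
where the standard metric on $\mathscr O(1)$ is the one given by the maximum of the coordinates. For $H\geq\hh$, it follows that a point $x$ is rational over $\K_{O(H)}$ if and only if $\hn(x)=O(H)$. It also follows, by comparison with the height of the Chow form, that $\ol L^{\dim X+1}\cdot X=O(H)$ for every subvariety $X$ defined over $\K_{O(H)}$.

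\subsection{Adelic Line Bundles}

We use adelic $\mathbb Q$-line bundles as in~\cite{Zh95,YZ}, written additively. Dropping the bar denotes the underlying line bundle. We write $\ol D\leq\ol D'$ if $\ol D'-\ol D$ is nef. If $0\leq\ol D_i\leq\ol N$ on a projective variety of dimension $r$, then $0\leq\ol D_0\cdots\ol D_r\leq\ol N^{r+1}$; we refer to this as \emph{domination}.

For maps $x,y$ to an abelian variety, we write $\ol L(x)=x^*\ol L$ and $\ol P(x,y)=\ol L(x+y)-\ol L(x)-\ol L(y)$. The bundle $\ol P$ is biadditive, and
$$\ol L(ax+by)=a^2\ol L(x)+ab\,\ol P(x,y)+b^2\ol L(y)$$
is nef. We use this formula as a definition when $a$ and $b$ are rational. For a section $s$, put $h(s)=\sum n_v\log\sup\|s\|_v$. We require the following results.

\begin{enumerate}
\item[(Z)] (Zhang~\cite[Theorem 1.10]{Zh95}.) If $V$ is an $r$-dimensional subvariety of an abelian variety over $\Qb$, then the points of $V$ of height at most $1+(\ol L^{r+1}\cdot V)/(L^r\cdot V)$ are Zariski dense.
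\item[(Y)] (Yuan~\cite[Theorem 2.2]{Yu08}, combined with Minkowski's theorem and approximation by ample models.) Let $\ol D$ and $\ol D'$ be nef on an integral projective variety of dimension $r$ over a number field, with $D-D'$ big. Then some multiple $k(D-D')$ has a nonzero section $s$ with
$$\frac{h(s)}{k}\leq 1-\frac{\ol D^{r+1}-(r+1)\ol D^r\ol D'}{(r+1)\on{vol}(D-D')}.$$
We also use Siu's inequality $\on{vol}(D-D')\geq D^r-rD^{r-1}D'$.
\item[(D)] (Yuan--Zhang~\cite[Ch.~4]{YZ}.) For a flat projective family of relative dimension $r$ over a smooth base, the Deligne pairing of $r+1$ integrable adelic line bundles is an integrable adelic line bundle on the base. It is multilinear, and it is nef if its arguments are. Its height at a point is the intersection number on the fiber. For a smooth family with smooth metrics, its curvature is the fiber integral of the product of the curvatures.
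\end{enumerate}

\section{Auxiliary Sections}\label{sec-aux}

In this section, we carry out the two standard halves of Vojta's method, keeping track of the height scales. Let $G$ be an abelian variety over $\K_0$, and let $H\geq\hh$. Let $X,Y\subset G$ be irreducible subvarieties of dimensions $d\geq1$ and $e$, defined over $\K_{O(H)}$ and $\K_{O(m^2H)}$ respectively. On $X\times Y$, with coordinates $(x,z)$ and dimension $n=d+e$, put
$$\ol M=\ol L(mx+z),\qquad \ol N=m^2\ol L(x)+\ol L(z).$$
Then $2\ol N-\ol M=\ol L(mx-z)$ is nef, and
\begin{equation}\label{eq-sizes}
N^n\asymp m^{2d},\qquad \ol N^{n+1}=O(m^{2d+2}H),\qquad M^n=m^{2d}L(x+z)^n.
\end{equation}
In particular, $M^n\asymp m^{2d}$ if addition is generically finite on $X\times Y$.

Choose finite linear projections $X\to\BP^d$ and $Y\to\BP^e$ over the same two fields. Call $(x,z)$ \emph{ordinary} if both projections are \'etale there. At such a point, affine coordinates on $\BP^d\times\BP^e$ are local coordinates. Let $\epsilon\in[0,1]$ be a rational constant, and let $s$ be a nonzero section of $k(M-\epsilon N)$. Its \emph{index} at the point is
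$$\on{ind}(s)=k^{-1}\min\big(|\mathbf i|/m^2+|\mathbf j|\big),$$
where the minimum runs over the multi-indices $(\mathbf i,\mathbf j)$ of the nonzero Taylor coefficients.

\subsection{The Height at a Point of Small Index}

\begin{lemma}\label{lem-deriv}
Let $(x,z)$ be ordinary, with $\hn(x)=O(H)$ and $\hn(z)=O(m^2H)$. For every constant $\eta>0$, we have
$$h_{\ol M-\epsilon\ol N}(x,z)\geq-h(s)/k-\eta\,m^2\hh-O\big(m^2H\on{ind}(s)\big).$$
\end{lemma}
\begin{proof}
We first control the metric. Let $\psi\colon G\times G\to G$ be one of the maps $x$, $z$, $x+z$, and fix $j\geq0$. The morphism $[2^j]\psi$ is given by finitely many tuples of forms over $\K_0$ with no common zero. By the Nullstellensatz, there are radii $\rho_v\leq1$, with $(-\log\rho_v)$ $\hh$-bounded, that have the following property. On each $v$-adic chordal ball of radius $\rho_v$, one coordinate of $[2^j]\psi$ is largest, up to a factor of $2$ at the archimedean places. This coordinate trivializes $4^j\psi^*L$ on the ball. By~\eqref{eq-tate}, the logarithm of its canonical norm oscillates by at most $c_v$, where $\sum n_vc_v\leq K\hh$ and $K$ does not depend on $j$.

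Now $\ol M-\epsilon\ol N$ is a combination of $\ol L(x)$, $\ol L(z)$, and $\ol L(x+z)$ with coefficients $O(m^2)$. Take $j$ large, and replace $s$ by a power. Then $k(M-\epsilon N)$ has a trivialization on each ball whose logarithmic norm oscillates by at most $c'_v$, where $\sum n_vc_v'\leq\eta km^2\hh$.

Next, near $x$ the variety $X$ is cut out by polynomials with invertible Jacobian matrix in the non-projected coordinates. These polynomials, the point $x$, and the inverse matrix are all defined over $\K_{O(H)}$. By the implicit function theorem, the local inverse of the projection converges on a polydisc of radius $r_v\leq1$ and maps it into the ball of radius $\rho_v$ about $x$, where $(-\log r_v)$ is $H$-bounded. In the same way, we obtain radii $r'_v$ at $z$ such that $(-\log r_v')$ is $m^2H$-bounded.

Choose $(\mathbf i,\mathbf j)$ realizing the index. The corresponding Taylor coefficient is a nonzero element $\partial s$ of the fiber of $k(M-\epsilon N)$ that does not depend on the trivialization. Cauchy's inequality gives
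$$\log\|\partial s\|_v\leq\log\sup\|s\|_v+c'_v-|\mathbf i|\log r_v-|\mathbf j|\log r'_v.$$
Since $k\,h_{\ol M-\epsilon\ol N}(x,z)=-\sum n_v\log\|\partial s\|_v$, summing over $v$ proves the lemma.
\end{proof}

\subsection{Points of Large Index}

We use the product theorem of Faltings in the explicit form given by J.-H.~Evertse, together with a count of the components. For a form of bidegree $(d_1,d_2)$, the index is defined using the weights $1/d_1$ and $1/d_2$.

\begin{lemma}\label{lem-product}
Given $d,e\geq1$ and $\iota>0$, there exists $K$ with the following property. Let $F$ be a nonzero form on $\BP^d\times\BP^e$ over $\Qb$ of bidegree $(d_1,d_2)$, where $d_1\geq Kd_2$. Then the points at which $F$ has index greater than $\iota$ are covered by at most $K$ proper subvarieties $Z_1\times Z_2$, each satisfying
$$\deg Z_1\deg Z_2\leq K,\qquad d_1h(Z_1)+d_2h(Z_2)\leq K(d_1+h(F)).$$
\end{lemma}
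\begin{proof}
Put $\iota'=\iota/(d+e+1)$, and let $I_j$ be the ideal sheaf generated by the derivatives of $F$ of weighted order at most $j\iota'$. For reasons of dimension, each point in question lies on a common irreducible component of the zero sets of $I_j$ and $I_{j+1}$, for some $j\leq d+e$. By~\cite[Theorems 1 and 2]{Ev}, any such component is a product $Z_1\times Z_2$ satisfying the stated bounds.

It remains to count the components for a given $j$ and given codimensions $s_1,s_2$. Every element of $I_j$ has index greater than $\iota'$ along $Z_1\times Z_2$. Counting monomials in local equations of $Z_1$ and $Z_2$, we see that $I_j$ has colength at least $d_1^{s_1}d_2^{s_2}/K$ at the generic point. On the other hand, $I_j$ is generated by forms of bidegree $(d_1,d_2)$. By B\'ezout's theorem, the sum of these colengths is at most $\binom{s_1+s_2}{s_1}d_1^{s_1}d_2^{s_2}$.
\end{proof}

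\begin{lemma}\label{lem-norm}
Given $s$, there is a nonzero form $F$ on $\BP^d\times\BP^e$ of bidegree $(m^2d_2,d_2)$, with $d_2\asymp k$ and $h(F)\leq K\max\{h(s),0\}+O(km^2H)$, whose index at the image of each ordinary point is at least $k\on{ind}(s)/d_2$.
\end{lemma}
\begin{proof}
Some coordinate function of $G$ pulls back to a nonzero section $s'$ of $L(mx-z)$, and $h(s')\leq K\hh$ by~\eqref{eq-tate}. Let $F$ be the norm of $s\,s'^k$, which is a section of $k(2-\epsilon)N$, along the finite map $X\times Y\to\BP^d\times\BP^e$. In the completed local ring at an ordinary point, $s$ divides $F$. This gives the assertion about the index. By~\eqref{eq-tate} and the Nullstellensatz, the metric of $\ol N$ differs from the pullback of the standard metric by an $m^2H$-bounded system. The coefficients of $F$ are bounded by its supremum on the unit polydisc, so the height bound follows.
\end{proof}

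\section{Proof of the Gap Principle}\label{sec-gap}

In this section, we prove the main theorem, granting one result whose proof is deferred to \S~\ref{sec-height}.

\begin{theorem}\label{thm-main}
For all $g$ and $\Delta$, there exist $c>0$, $N$, and $m_0$ such that, for $(A,L,C,W)$ as in the introduction and $m\geq m_0$, at most $N$ points $p\in C(\Qb)$ satisfy~\eqref{eq-main}.
\end{theorem}

\subsection{Exceptional Configurations}

\begin{defn}\label{def-exc}
An \emph{exceptional configuration} consists of an abelian variety $A$ over $\K$, irreducible subvarieties $C,Z\subset A$, and the ultraproduct $\Sigma$ of a sequence of finite subsets of $C\times Z$, subject to the following conditions:
\begin{enumerate}
\item $C$ is a curve generating $A$, and $Z$ has codimension at least $2$ and finite stabilizer.
\item $\Sigma$ is infinite, and each proper closed subset of $C$ or of $Z$ contains the corresponding coordinate of only finitely many elements of $\Sigma$.
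\item $\hn(mp+z)=o(m^2\hh)$ for all $(p,z)\in\Sigma$.
\end{enumerate}
\end{defn}

\begin{remark}\label{rem-worst}
We may always choose the worst element of $\Sigma$ in each term. Hence an $O$-estimate that holds for each element holds with a single constant. For the same reason, the finite number in (b) is bounded in terms of the degree of the closed subset.
\end{remark}

\begin{lemma}\label{lem-config}
If Theorem~\ref{thm-main} is false, then an exceptional configuration exists.
\end{lemma}
\begin{proof}
Take a sequence of counterexamples with $c\to0$ and $N,m_0\to\infty$. We may assume that $L$ is very ample. We obtain $A$, $C$, and $W$ over $\K$, and an infinite set $\Sigma\subset C\times(-W)$ with distinct first coordinates on which $\hn(mp+z)=o(m^2h_*(A,W))$. Let $Z\subset-W$ be an irreducible subvariety of least dimension that contains the second coordinates of infinitely many elements, and discard the other elements. Then (b) holds.

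Let $B$ be the identity component of the stabilizer of $Z$, and replace everything by its image in $A/B$. The image of $C$ is a generating curve, and the fibers of $C$ over it are finite. So (a) and (b) hold. Canonical heights grow by at most a constant factor under the quotient map. Moreover, $h_*(A,W)\leq\max\{1,h_{\mathrm{Fal}}(A/B)\}=O(\hh)$, where $\hh$ now refers to $A/B$. So (c) holds.
\end{proof}

For the rest of the section, we fix an exceptional configuration and write $g=\dim A$.

\subsection{A Vojta Inequality}

The next proposition is a form of G.~R\'emond's generalized Vojta inequality~\cite{Re}.

\begin{proposition}\label{prop-vojta}
Let $G$ be an abelian variety over $\K_0$, and suppose that $\hh=o(H)$. Let $x,z\in G(\K)$ satisfy $\hn(x)=O(H)$ and $\hn(mx+z)=o(m^2H)$. Let $X$ be the smallest subvariety over $\K_{o(H)}$ containing $x$, and let $Y$ be the smallest subvariety over $\K_{o(m^2H)}$ containing $z$. If addition is generically finite on $X\times Y$, then $\hn(x)=o(H)$.
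\end{proposition}
\begin{proof}
Suppose not. Then $\hn(x)\asymp H$ and $\hn(z)\asymp m^2H$, so $X$ and $Y$ have positive dimension. Choose $H'\geq\hh$ with $H'=o(H)$ such that $X$, $Y$, and the projections of \S~\ref{sec-aux} are defined over $\K_{O(H')}$ and $\K_{O(m^2H')}$. By the minimality of $X$ and $Y$, the point $(x,z)$ is ordinary.

By~\eqref{eq-sizes} and Siu's inequality, $\on{vol}(M-\epsilon N)\asymp m^{2d}$ for a small constant $\epsilon>0$. By (Y) and domination, there is a section $s$ of some $k(M-\epsilon N)$ with $h(s)\leq Kkm^2H'$. But
$$h_{\ol M-\epsilon\ol N}(x,z)\leq-\epsilon m^2\hn(x)+o(m^2H).$$
By Lemma~\ref{lem-deriv}, the index of $s$ at $(x,z)$ is bounded below by a positive constant. Now apply Lemmas~\ref{lem-norm} and~\ref{lem-product} with $H'$. Either the image of $x$ lies in a proper subvariety of $\BP^d$ of bounded degree and height $O(H')$, or the image of $z$ lies in a proper subvariety of $\BP^e$ of bounded degree and height $O(m^2H')$. Each alternative contradicts minimality.
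\end{proof}

To verify the hypothesis, we use a classical observation (compare~\cite{Deb}).

\begin{lemma}\label{lem-sum}
Let $X$ and $Y$ be irreducible subvarieties of an abelian variety over $\K$. If $X+Y$ has finite stabilizer, then addition is generically finite on $X\times Y$.
\end{lemma}
\begin{proof}
Suppose that the fiber over a general $u\in X+Y$ has positive dimension. Choose a component of it that meets the smooth locus, and let $F\subset X$ be its projection. The tangent spaces to $F$ at general points lie in $T_u(X+Y)$. They span the Lie algebra of the nonzero abelian subvariety generated by $F-F$. There are only countably many abelian subvarieties, so one nonzero $B$ satisfies $\on{Lie}B\subset T_u(X+Y)$ for all smooth points $u$. Then $B$ stabilizes $X+Y$.
\end{proof}

\subsection{Bounding the Heights}

\begin{proposition}\label{prop-low}
After translating $C$, $Z$, and $\Sigma$, we may assume that $\hn(p)=O(\hh)$ and $\hn(z)=O(m^2\hh)$ on $\Sigma$, that $C$ is defined over $\K_0$, and that $Z$ is defined over $\K_{O(m^2\hh)}$.
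\end{proposition}
\begin{proof}
\emph{Step 1: Choosing a scale.} Let $\Delta'$ bound the degrees of $C$ and $Z$. By Remark~\ref{rem-worst}, there is a constant $r$ such that no proper closed subset of $C$ or $Z$ of degree at most $\Delta'^2$ contains the coordinates of $r$ elements of $\Sigma$. So for any $r$ elements, $C$ is the common zero set of the forms of degree $\Delta'$ that vanish at their first coordinates. The same holds for $Z$ with second coordinates, and it remains true after translation.

Termwise, choose $r$ elements for which $\max\hn(p-p')$ is least, and let $H$ be $\hh$ plus this minimum. Translate so that one of them is $(0,0)$; this preserves Definition~\ref{def-exc}. The chosen elements now satisfy $\hn(p)\leq H$ and $\hn(z)=O(m^2H)$. Hence $C$ is defined over $\K_{O(H)}$, and $Z$ over $\K_{O(m^2H)}$.

\emph{Step 2: All elements satisfy $\hn(p)=O(H)$.} If $H=o(\hn(p))$, apply Proposition~\ref{prop-vojta} to $(p,z)$ at the scale $\hn(p)$. We have $X=C$ and $Y\subset Z$. Addition is generically finite on $C\times Y$, since otherwise $C-C$ would stabilize $Y$. The conclusion $\hn(p)=o(\hn(p))$ is absurd. So $\hn(p)\leq K_1H$ on $\Sigma$ for a single constant $K_1$.

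\emph{Step 3: We have $H=O(\hh)$.} Suppose that $\hh=o(H)$, and put $\K_1=\K_{o(H)}$ and $\K_2=\K_{o(m^2H)}$. Let $C$ and $Z$ be defined over a field $F$ of finite transcendence degree $t$. As $Z$ has finite stabilizer, the cosets of positive dimension in $Z$ fill a proper closed subset~\cite{Ka}. Take $k$ distinct elements $(p_i,z_i)\in\Sigma$ with $z_i$ outside this subset, where $k$ is a large constant.

Put $x=(p_i)$ and $z=(z_i)$ in $A^k$, and let $X$ and $Y$ be their closures over $\K_1$ and $\K_2$. Let $B$ be the identity component of the stabilizer of $X+Y$, with quotient map $\phi$. By Lemma~\ref{lem-sum} and Proposition~\ref{prop-vojta}, applied in $A^k/B$, the point $\phi(x)$ is rational over $\K_1$. Therefore
\begin{equation}\label{eq-dimB}
\dim B=\dim(X+Y)-\dim\phi(Y)\leq\on{trdeg}\big(x/\K_1\big)+\on{trdeg}\big(z/\K_2(\phi(z))\big).
\end{equation}

Let $B_i\subset A$ be the identity component of the $i^{\mathrm{th}}$ projection of $\{b\in B:b_1=\dots=b_{i-1}=0\}$, so that $\dim B=\sum\dim B_i$. The coset $p_i+B_i$ is algebraic over $\K_1(p_1,\dots,p_{i-1})$, and $z_i+B_i$ is algebraic over $\K_2(\phi(z),z_1,\dots,z_{i-1})$. Adjoin $F$, and then adjoin the coordinates one at a time. This bounds the right side of~\eqref{eq-dimB} by
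$$2t+\sum_i\Big(\dim\big(C\cap(p_i+B_i)\big)+\dim\big(Z\cap(z_i+B_i)\big)\Big).$$
The $i^{\mathrm{th}}$ summand is zero if $B_i=0$, and it is at most $\dim B_i-1$ otherwise. Indeed, if $B_i=A$, it is $1+\dim Z\leq g-1$. If $0\neq B_i\neq A$, then $C$ meets the coset in a finite set, and $Z$ does not contain $z_i+B_i$. So at most $2t$ of the $B_i$ are nonzero, and $\dim B\leq2tg$.

Lifting $\phi(x)$ to a $\K_1$-point, we find $b\in B$ with $\hn(p_i-b_i)=o(H)$ for all $i$. Each $b_i$ is the value at $b$ of a homomorphism $B\to A$, and $\on{Hom}(B,A)$ has rank at most $8tg^2$. Termwise, the $b_i$ therefore lie in a ball of radius $\sqrt{2K_1H}$ in a Euclidean space of dimension at most $8tg^2$. Neither bound depends on $k$. If $k$ is large, the pigeonhole principle yields $r$ of the $p_i$ with $\hn(p_i-p_j)\leq H/2$. Then $H\leq\hh+H/2$, which is a contradiction.
\end{proof}

\subsection{Conclusion of the Proof}

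Put $e=\dim Z$ and $n=e+1$, and let $\ol M=\ol L(mp+z)$ on $C\times Z$. As in Step~2, addition is generically finite on $C\times Z$, so $M^n\asymp m^2$.

\begin{proposition}\label{prop-small}
We have $\ol M^{n+1}=o(m^4\hh)$.
\end{proposition}
\begin{proof}
Otherwise, (Y) gives a section $s$ of some $kM$ with $h(s)\leq-c'km^2\hh$ for a constant $c'>0$. All but finitely many elements of $\Sigma$ are ordinary, and we discard the rest. Apply Lemma~\ref{lem-deriv} with $H=\hh$, $\epsilon=0$, and $\eta=c'/2$. By condition (c) and Remark~\ref{rem-worst}, the index of $s$ is at least a fixed positive constant at every element of $\Sigma$. By Lemmas~\ref{lem-norm} and~\ref{lem-product}, there are proper closed subsets of $C$ and $Z$, of bounded degree, such that every element has a coordinate in one of them. (If $e=0$, count the zeros of a form on $\BP^1$ instead.) This contradicts condition (b).
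\end{proof}

Propositions~\ref{prop-low} and~\ref{prop-small} contradict Theorem~\ref{thm-height} below. So no exceptional configuration exists, and Theorem~\ref{thm-main} follows from Lemma~\ref{lem-config}.

\section{The Height of $[m]C+Z$}\label{sec-height}

This section supplies the remaining ingredient.

\begin{theorem}\label{thm-height}
Let $C$ be a curve over $\K_0$ generating $A$. Let $Z\subset A$ be an irreducible subvariety over $\K_{O(m^2\hh)}$ of dimension $e\leq g-2$ with finite stabilizer, and put $n=e+1$. Then $\ol L(mp+z)^{n+1}\geq c\,m^4\hh$ on $C\times Z$ for some constant $c>0$.
\end{theorem}

We assume throughout that
\begin{equation}\label{eq-assume}
\ol L(mp+z)^{n+1}=o(m^4\hh)
\end{equation}
and derive a contradiction. The case $\hh=O(1)$ is settled in \S~\ref{sec-bounded}, and the case $\hh\to\infty$ occupies \S\S~\ref{sec-divide}--\ref{sec-transfer}.

\subsection{Intersection Numbers in Families}\label{sec-families}

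For the moment we work over $\Qb$. Let $Y\subset A^r$ be a subvariety with coordinates $y_1,\dots,y_r$, and let $z$ be the coordinate on an $e$-dimensional subvariety $Z\subset A$. A \emph{monomial} is a product of $e+\dim Y+1$ factors $\ol P(u,u')$ with $u,u'\in\{z,y_1,\dots,y_r\}$; note that $\ol P(u,u)=2\ol L(u)$. Its \emph{order} $w$ is the number of occurrences of $z$. Let $\Phi(Z)$ be its value on $Z\times Y$, and extend $\Phi$ linearly to cycles.

\begin{lemma}\label{lem-order}
We have $\Phi([-1]Z)=(-1)^w\Phi(Z)$, and $\Phi=0$ unless $2e\leq w\leq2e+2$. Let $Z_t$ be a flat family of subschemes of $A$, generically integral, over a smooth projective variety $T$.
\begin{enumerate}
\item If $w=2e$, then $\Phi(Z_t)$ does not depend on $t$.
\item If $w=2e+1$, then for zero-cycles $\xi=\sum n_it_i$ of degree zero, the value of $\Phi$ on $Z_\xi=\sum n_iZ_{t_i}$ depends only on the image $\on{alb}(\xi)$ in $\on{Alb}(T)$.
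\end{enumerate}
\end{lemma}
\begin{proof}
The first formula follows from biadditivity. Let $\ol D$ be the Deligne pairing of the monomial, a bundle on $T$. For rational $b>0$, put $\ol N_b=b^2\ol L(z)+\sum\ol L(y_i)$. By the projection formula, the Deligne pairing of $\ol N_b$ with itself is numerically $b^{2e}\ol D_0+b^{2e+2}\ol D_2$, where $\ol D_0$ is a constant. If we replace $z$ by $bz$, each factor of the monomial is a difference of two nef bundles that are at most $4\ol N_b$. Hence
\begin{equation}\label{eq-squeeze}
K\big(b^{2e-w}\ol D_0+b^{2e+2-w}\ol D_2\big)\pm\ol D\quad\text{is nef for all }b,
\end{equation}
with $K$ independent of $b$. Letting $b\to0$ or $b\to\infty$ proves the vanishing statement.

Now let $w\leq2e+1$, and let $b\to0$. We find that $D$ is numerically trivial, and that the curvature measures of $\ol D$ vanish at every place on every curve in $T$. By the Faltings--Hriljac theorem~\cite{Fa84}, applied on a curve through the support of $\xi$, the height $h_{\ol D}(\xi)$ is a fixed multiple of the N\'eron--Tate pairing of $D\in\on{Pic}^0(T)\otimes\mathbb Q$ with $\on{alb}(\xi)$. This proves (b). If $w=2e$, then~\eqref{eq-squeeze} also shows that $h_{\ol D}$ is bounded on $T(\Qb)$. Every point of $\on{Alb}(T)$ is a sum of a bounded number of differences of points of $T$. So the homomorphism in (b) is bounded, and hence zero.
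\end{proof}

Returning to Theorem~\ref{thm-height}, take the smallest subvariety over $\K_0$ of the Hilbert scheme that contains $[Z]$, and let $T$ be a resolution of it. Then $Z=Z_t$ for a point $t\in T$ that is rational over $\K_{O(m^2\hh)}$. Let $T^\circ$ be a dense open subset over $\K_0$ on which the members are integral with finite stabilizer. Fix $t_0\in T^\circ(\K_0)$, and put $Z_0=Z_{t_0}$. Termwise, $Z_0$ is homologous to $Z$ under every complex embedding.

\subsection{Consequences of Small Height}

Call a sequence of algebraic points of $C\times Z$, chosen in each term, \emph{small} if it eventually leaves every proper closed subset and $\sup\hn(mp+z)=o(m^2\hh)$. We use the same word for $(C\times Z)^2$, imposing the bound on both factors. Small sequences in $C\times Z$ exist by~\eqref{eq-assume} and (Z), applied to $[m]C+Z$. If $(y_j)$ is one, then $(y_j,y_{j'})$ is small in $(C\times Z)^2$ whenever $j'$ grows fast enough with $j$.

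On $(C\times Z)^2$, put $v=mp+z$ and $v'=mp'+z'$, and consider the formal products
$$\Xi_0=\ol L(v)^n\,\ol L(v')^n,\qquad \Xi_1=-\ol L(v)^e\,\ol L(v')^e\,\ol P(v,v')^2.$$
Let $\deg\Xi_i$ denote the corresponding geometric intersection numbers. Let $\ol\Lambda$ be $\ol L(p)+\ol L(p')$, twisted by a constant so that heights increase by $\hh$. Call an adelic line bundle $\ol E$ on $C\times C$ \emph{moderate} if $-K\ol\Lambda\leq\ol E\leq K\ol\Lambda$ for some constant $K$.

\begin{lemma}\label{lem-compare}
If $\ol E$ is moderate, there is a sequence $\ell(\ol E)=O(\hh)$ with the following properties:
\begin{enumerate}
\item Along any small sequence, the upper and lower limits of $h_{\ol E}$ are $\ell(\ol E)+o(\hh)$.
\item We have $\Xi_i\cdot\ol E=\ell(\ol E)\deg\Xi_i+o(m^4\hh)$ for $i\in\{0,1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a positive definite rational form $Q=(q_1,q_2,q_3)$, put $\ol M_Q=q_1\ol L(v)+q_2\ol P(v,v')+q_3\ol L(v')$. This bundle is nef, $M_Q^{2n}\asymp m^4$, and its height is $o(m^2\hh)$ along a small sequence. Both $\ol M_Q$ and $m^2\ol\Lambda$ are bounded by a constant multiple of $\ol N=m^2\ol\Lambda+\ol L(z)+\ol L(z')$. Here $N^{2n}=O(m^4)$ and $\ol N^{2n+1}=O(m^6\hh)$. So $\ell_Q=\ol M_Q^{2n}\ol E/M_Q^{2n}$ is $O(\hh)$.

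For a small constant $\tau>0$, apply (Y) to $\ol D=\ol M_Q+\tau m^2(\ol E+K\ol\Lambda)$ and $\ol D'=\tau m^2K\ol\Lambda$. By Siu's inequality and domination,
\begin{align*}
\on{vol}(D-D')&=M_Q^{2n}+O(\tau m^4),\\
\ol D^{2n+1}-(2n+1)\ol D^{2n}\ol D'&\geq(2n+1)\tau m^2\,\ol M_Q^{2n}\ol E-O(\tau^2m^6\hh),
\end{align*}
uniformly in $\tau$. A small sequence eventually avoids the zeros of the resulting section. Hence $\liminf h_{\ol E}\geq\ell_Q-O(\tau\hh)-o(\hh)$. Let $\tau\to0$, and repeat the argument with $-\ol E$. This proves (a) with $\ell=\ell_Q$, and it shows that $\ell_Q$ is independent of $Q$ up to $o(\hh)$. Thus the polynomial $\ol M_Q^{2n}\ol E-\ell M_Q^{2n}$ in $Q$ is $o(m^4\hh)$ at each positive definite $Q$. By interpolation, so are its coefficients, which proves (b).
\end{proof}

\subsection{The Case of Bounded Moduli}\label{sec-bounded}

Suppose that $\hh=O(1)$. First consider one complex embedding, and give $\on{Lie}A$ the metric defined by $L$. Let $\Pi(p,z)$ be the orthogonal projector onto $T_pC+T_zZ$. The curvature form of $\ol M_Q$ is a Gram form. Expanding its determinant, we see that the top-degree form of $\Xi_1$ is a positive constant times $\on{Tr}\big(\Pi(p,z)\Pi(p',z')\big)$ times that of $\Xi_0$.

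Push both forms forward to $C\times C$, and normalize them to probability measures $\mu_0$ and $\mu_1$. The density of $\mu_1$ with respect to $\mu_0$ is proportional to $\on{Tr}\big(\Pi(p)\Pi(p')\big)$, where $\Pi(p)$ is a weighted average of $\Pi(p,z)$ over $z$. These measures arise by integrating invariant forms over $Z\times Z$. So they are independent of $m$ and depend only on the homology class of $Z$, and we may compute them using $Z_0$. We also see that $\deg\Xi_i\asymp m^4$.

We claim that $\mu_0\neq\mu_1$. Otherwise $\on{Tr}\big(\Pi(p)\Pi(p')\big)$ is constant, so $\on{Tr}\big((\Pi(p)-\Pi(p'))^2\big)=0$, and the Hermitian operator $\Pi(p)$ is independent of $p$. It fixes $T_pC$ for almost all $p$, and these lines span $\on{Lie}A$. So it is the identity. But its trace is $n<g$.

Now spread out $(A,C,Z_0)$ to flat families over a smooth affine variety $S$ over a totally imaginary number field $F\subset\BC$, with $C$ generating $A$ in every fiber. Our data form the fiber at a point $s\in S(\K_0)$, which has bounded height. So some compact set $\Omega\subset S(\BC)$ contains at least half of the conjugates of $s$ over $F$.

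The measures $\mu_i$ vary continuously over $S(\BC)$. By the claim and a partition of unity, there is a smooth function $f$ with compact support on the total space of $A\times A$ such that $\int f\,d(\mu_1-\mu_0)$ is nonnegative on every fiber and at least $1$ over $\Omega$. Let $\ol E$ be the trivial bundle, with the metric $e^{-f}$ at the places above the given embedding of $F$ and the trivial metric elsewhere. It is moderate because $f$ has compact support. But
$$\frac{\Xi_1\cdot\ol E}{\deg\Xi_1}-\frac{\Xi_0\cdot\ol E}{\deg\Xi_0}\geq\frac1{2[F:\mathbb Q]},$$
whereas the left side is $o(1)$ by Lemma~\ref{lem-compare}. This is the desired contradiction.

\subsection{Dividing $Z$ by $m$}\label{sec-divide}

From now on, suppose that $\hh\to\infty$. We begin by centering $C$. Take a small sequence $(p_j,z_j)$ in $C\times Z$. By Lemma~\ref{lem-compare}, applied to $\ol L(p)$, we have $\limsup\hn(p_j)=O(\hh)$. Termwise, pass to a subsequence along which $p_j$ converges weakly in the Hilbert space completion of $A(\Qb)\otimes\mathbb R$. Since $A(\Qb)$ is divisible, it contains a point $a$ within distance $1$ of the limit, and $\hn(a)=O(\hh)$.

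Replace $C$ by $C-a$ and $Z$ by $Z+ma$. This preserves all of our hypotheses, and we choose $T$ and $Z_0$ afresh. If $j'$ grows fast enough, the height of $\ol P(p,p')$ at $(p_j,p_{j'})$ now has a limit in $[0,2]$. So Lemma~\ref{lem-compare} gives
\begin{equation}\label{eq-center}
\Xi_1\cdot\ol P(p,p')=o(m^4\hh).
\end{equation}

For cycles $Z,Z'$ of dimension $e$ and rational $a$, put $v_a=ap+z$ and $v_a'=ap'+z'$. Define
\begin{align*}
F(a;Z)&=\ol L(v_a)^{n+1}\cdot(C\times Z),\\
\Psi(a;Z,Z')&=-\ol L(v_a)^e\,\ol L(v_a')^e\,\ol P(v_a,v'_a)^2\,\ol P(p,p')\cdot(C\times Z\times C\times Z').
\end{align*}
Expand these into monomials, and apply the vanishing statement of Lemma~\ref{lem-order} to each of the factors $C$, $Z$, $Z'$. In $F$, the orders in $p$ and $z$ sum to $2e+4$. In $\Psi$, they sum to $2e+3$, and the same holds for $p'$ and $z'$. The order in $p$ is at least $2$. Therefore
$$F(a;Z)=\sum_{i=0}^2a^{4-i}F_i(Z),\qquad\Psi(a;Z,Z')=\sum_{i,j=0}^1a^{4-i-j}\Psi_{ij}(Z,Z'),$$
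where $F_i$ has order $2e+i$ in $z$, and $\Psi_{ij}$ has orders $2e+i$ and $2e+j$ in $z$ and $z'$. By domination, each of these functions is $O(\hh)$ on cycles defined over $\K_0$.

\begin{proposition}\label{prop-divide}
There is a cycle $Z^*$ with rational coefficients, defined over $\K_0$ and homologous to $Z_0$, such that
$$F_0(Z^*)+\tfrac12F_1(Z^*)=o(\hh)\qquad\text{and}\qquad\Psi(1;Z^*,Z^*)=o(\hh).$$
\end{proposition}
\begin{proof}
The quadratic polynomial $q(a)=F(a;Z)/a^2$ is nonnegative, so $q'(m)^2\leq4F_0(Z)q(m)$. Here $F_0(Z)=F_0(Z_0)=O(\hh)$ by Lemma~\ref{lem-order}, and $q(m)=o(m^2\hh)$ by~\eqref{eq-assume}. Together with~\eqref{eq-center}, this gives
\begin{equation}\label{eq-relations}
F_0(Z)+\frac{F_1(Z)}{2m}=o(\hh),\qquad m^{-4}\Psi(m;Z,Z)=o(\hh).
\end{equation}

The variety $\on{Alb}(T)$ is defined over $\K_0$, and $\on{alb}(t-t_0)$ has canonical height $O(m^2\hh)$. Termwise, choose $y$ with $my=\on{alb}(t-t_0)$. Then $\hn(y)=O(\hh)$, so $y$ is rational over $\K_0$. For large $r$, the map $(T^\circ)^{2r}\to\on{Alb}(T)$ given by a sum of $r$ differences is surjective. As $\K_0$ is algebraically closed, we have $y=\on{alb}(\xi)$ for a zero-cycle $\xi$ of degree zero supported on $T^\circ(\K_0)$. Put
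$$Z^*=\tfrac12\big(Z_0+[-1]Z_0\big)+Z_\xi,$$
where the sums are sums of cycles. This cycle is homologous to $Z_0$.

By Lemma~\ref{lem-order}, a monomial of order $2e$ takes the same value on $Z$, $Z_0$, and $Z^*$. A monomial of order $2e+1$ satisfies $\Phi(Z)=\Phi(Z_0)+m\Phi(Z_\xi)$ and $\Phi(Z^*)=\Phi(Z_\xi)$. Apply this to $F_0$, to $F_1$, and to each argument of $\Psi_{ij}$. We find that the two expressions in~\eqref{eq-relations} differ from those in the proposition by $O(\hh/m)$.
\end{proof}

\subsection{A Curvature Inequality}\label{sec-curv}

The integer $m$ has now disappeared. Spread out $A$, together with resolutions of $C$ and of the components of $Z^*$, to smooth projective families over a smooth variety $S$ over a number field. We may arrange that our data form the fiber at a point $s\in S(\K_0)$ that is generic over $\Qb$. Shrink $S$ so that in every complex fiber, $C$ generates $A$, the variety $Z_0$ has finite stabilizer, and $Z^*$ is homologous to $Z_0$.

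The canonical metrics make $\ol L$ a nef adelic line bundle on the abelian scheme~\cite[Theorem 6.1.1]{YZ}. Its curvature is the Betti form $\omega=i\sum\alpha_j\wedge\ol\alpha_j$. To describe the $\alpha_j$, let $\tau$ be a local period matrix and $u$ the fiber coordinate. Then $\alpha=(\alpha_1,\dots,\alpha_g)$ is obtained from
\begin{equation}\label{eq-betti}
du-d\tau\,(\on{Im}\tau)^{-1}\on{Im}u
\end{equation}
by an invertible matrix that depends only on the point of the base. It is additive on fiber products, and it identifies $\on{Lie}A$ with $V=\BC^g$.

By (D), there are integrable adelic line bundles $\ol R$, $\ol\Psi$, and $\ol\Gamma$ on $S$, with smooth curvature, whose heights are
$$F_0(Z^*)+\tfrac12F_1(Z^*),\qquad\Psi(1;Z^*,Z^*),\qquad\ol L^2\cdot C.$$

\begin{lemma}\label{lem-curv}
There are a constant $K$ and a semipositive $(1,1)$-form $\sigma$ on $S(\BC)$ such that
$$c_1(\ol R)+\delta^{-1}c_1(\ol\Psi)+\delta Kc_1(\ol\Gamma)\geq\sigma\quad\text{for all }\delta>0,$$
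and such that every null vector $\kappa$ of $\sigma$ satisfies $d\tau(\kappa)=0$.
\end{lemma}
\begin{proof}
Fix a tangent vector $\kappa$ to $S(\BC)$, and lift it to the families using local holomorphic coordinates. Let $t$ be a coordinate on $C$, and let $t_1,\dots,t_e$ be coordinates on a component of $Z^*$. Put
$$\dot p=\alpha(\partial_t),\quad\beta=\alpha(\kappa\wedge\partial_t),\quad\zeta=\alpha(\partial_{t_1}\wedge\dots\wedge\partial_{t_e}),\quad\zeta'=\alpha(\kappa\wedge\partial_{t_1}\wedge\dots\wedge\partial_{t_e}).$$
These do not depend on the lifts. The first two are $(1,0)$-forms on $C$, and the last two are $(e,0)$-forms on $Z^*$, all with values in exterior powers of $V$. We write $\doteq$ for equality up to a positive factor depending only on $e$. Unmarked integrals are taken over $C\times Z^*$.

\emph{Step 1: The forms of $\ol R$ and $\ol\Gamma$.} The map $ap+z$ sends $\kappa\wedge\partial_t\wedge\partial_{t_1}\wedge\dots\wedge\partial_{t_e}$ to $a^2\beta\wedge\zeta-a\,\dot p\wedge\zeta'$. So the curvature of $F(a;Z^*)$ on $\kappa$ is $\doteq\int|a^2\beta\wedge\zeta-a\,\dot p\wedge\zeta'|^2$. Put $\rho=\beta\wedge\zeta-\dot p\wedge\zeta'$. Reading off the coefficients of $a^4$ and $a^3$, we obtain
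\begin{equation}\label{eq-curvR}
c_1(\ol R)(\kappa)\doteq\on{Re}\int\langle\rho,\beta\wedge\zeta\rangle.
\end{equation}
In the same way, $c_1(\ol\Gamma)(\kappa)\doteq\int_C|\beta|^2$.

\emph{Step 2: The form of $\ol\Psi$.} For a triple $J=(\theta_1,\theta_2,\theta_3)$ of forms chosen from the $\alpha_j$ and $\ol\alpha_j$, define a $1$-form on the base by the fiber integral
$$u_J=\int\omega(p+z)^e\wedge\theta_1(p+z)\wedge\theta_2(p+z)\wedge\theta_3(p).$$
The fibers have dimension $n=e+1$. So $u_J=0$ if the three forms have the same type, and $u_J$ has type $(1,0)$ if exactly one is conjugated. We have
$$c_1(\ol P(x,x'))=i\sum_j\big(\alpha_j(x)\wedge\ol\alpha_j(x')-\ol\alpha_j(x)\wedge\alpha_j(x')\big).$$
Multiply out the three factors of this shape in $\Psi$, and integrate over each copy of $C\times Z^*$. The result is
$$c_1(\ol\Psi)=2i\sum_Ju_J\wedge\ol u_J,$$
where $J$ runs over the triples with exactly one conjugated entry. In particular, $c_1(\ol\Psi)\geq0$, although $Z^*$ need not be effective.

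Let $\mathbf e_j$ be the standard basis of $V$, and take $J=(\alpha_j,\alpha_k,\ol\alpha_l)$. The form $\ol\alpha_l(p)$ vanishes on the tangent vectors to $Z^*$. Expanding $\omega^e$, we see that $u_J(\kappa)$ is a fixed nonzero multiple of $\int\langle\rho,\dot p_l\,\mathbf e_j\wedge\mathbf e_k\wedge\zeta\rangle$. Hence every linear map $\gamma\colon V\to\bigwedge^2V$ satisfies
\begin{equation}\label{eq-normal}
\Big|\int\langle\rho,\gamma(\dot p)\wedge\zeta\rangle\Big|\leq K\,\|\gamma\|\,c_1(\ol\Psi)(\kappa)^{1/2}.
\end{equation}

\emph{Step 3: The inequality.} Choose $\gamma$ so that $\beta^\perp=\beta-\gamma(\dot p)$ is orthogonal, in $L^2(C)$, to the coordinates $\dot p_l$. The Gram matrix of the $\dot p_l$ is positive definite, because $C$ generates $A$. Its eigenvalues are determined by the homology class of $C$ and the polarization, so they are constant on $S(\BC)$. Therefore $\|\gamma\|^2\leq Kc_1(\ol\Gamma)(\kappa)$.

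Integrating first over $C$, we see that $\beta^\perp\wedge\zeta$ is orthogonal to $\dot p\wedge\zeta'$ and to $\gamma(\dot p)\wedge\zeta$. So
$$\int\langle\rho,\beta^\perp\wedge\zeta\rangle=\int|\beta^\perp\wedge\zeta|^2=\int_{C\times Z_0}|\beta^\perp\wedge\zeta|^2.$$
The last equality holds because, for each point of $C$, the integrand is a translation-invariant form on $A$, and $Z^*$ is homologous to $Z_0$. Let $\sigma(\kappa)$ be the right side, multiplied by the factor implicit in~\eqref{eq-curvR}. This defines a semipositive form. By~\eqref{eq-curvR} and~\eqref{eq-normal},
$$c_1(\ol R)(\kappa)\geq\sigma(\kappa)-K\sqrt{c_1(\ol\Psi)(\kappa)\,c_1(\ol\Gamma)(\kappa)},$$
and the stated inequality follows.

\emph{Step 4: The null vectors.} If $\sigma(\kappa)=0$, then $\beta\wedge\zeta=\gamma(\dot p)\wedge\zeta$ on $C\times Z_0$, and the right side is holomorphic in $t$. By~\eqref{eq-betti}, we have $\partial_{\bar t}\beta=\vartheta(\dot p)\wedge\dot p$, where $\vartheta$ is an antilinear endomorphism of $V$ that vanishes only if $d\tau(\kappa)=0$. So $\vartheta(\dot p(t'))\wedge\dot p(t)\wedge\zeta$ vanishes when $t'=t$. It is holomorphic in $t$ and antiholomorphic in $t'$, so it vanishes identically.

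The values of $\dot p$ span $V$. Hence $\vartheta(x)\wedge y\wedge\zeta=0$ for all $x,y\in V$. Since $e\leq g-2$, this forces $\vartheta(x)\wedge\zeta=0$. Thus $\vartheta(x)$ is everywhere tangent to $Z_0$. As $Z_0$ has finite stabilizer, $\vartheta=0$.
\end{proof}

\subsection{From Curvature to Heights}\label{sec-transfer}

The last lemma is a variant of the height inequalities of~\cite{DGH} and~\cite[\S~5.3]{YZ}. We need its constant to be uniform in a parameter.

\begin{lemma}\label{lem-transfer}
Let $S$ be a smooth quasi-projective variety of dimension $r\geq1$ over a number field, and let $\ol\lambda$ be the pullback of the Fubini--Study bundle under a morphism to projective space. Let $\ol G_\delta$ be a Laurent polynomial in $\delta$ whose coefficients are integrable adelic line bundles with smooth curvature on $S(\BC)$. Suppose that $c_1(\ol G_\delta)$ is positive definite for all $\delta>0$. Suppose also that at each point $y\in S(\BC)$, we have $c_1(\ol G_\delta)\geq c(y)\,c_1(\ol\lambda)$ for some $c(y)>0$ independent of $\delta$. Then there exists $c>0$ such that, for each small rational $\delta>0$, the function $h_{\ol G_\delta}-c\,h_{\ol\lambda}$ is bounded below on a dense Zariski open subset.
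\end{lemma}
\begin{proof}
Shrink $S$ so that it has trivial canonical bundle and is the complement of an ample divisor $D$ in a projective model.

We first check that the geometric adelic line bundle $G_\delta$ is nef. Let $\epsilon>0$ be rational. By the definition of an adelic line bundle, some smooth projective model of $S$ carries a metrized $\mathbb Q$-line bundle $G'$ that differs from $G_\delta$ by at most $\epsilon D$ in either direction, Green functions included. The metric of $\ol G_\delta$ therefore extends to a singular semipositive metric on $G'+\epsilon D$. The multiplier ideal $\mathscr J_k$ of its $k^{\mathrm{th}}$ power contains $\mathscr O(-\lceil2k\epsilon\rceil D)$. By Siu's uniform global generation theorem~\cite[Ch.~6]{Dem}, the sheaf $\mathscr O(\Theta+k(G'+\epsilon D))\otimes\mathscr J_k$ is globally generated for a divisor $\Theta$ independent of $k$. We may take $\Theta$ to be the canonical divisor plus a multiple of a very ample divisor, both supported on the boundary. Blowing up $\mathscr J_k$ and dividing by a large $k$, we obtain a nef model within $4\epsilon D$ of $G_\delta$. So $G_\delta$ is nef.

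By the formula of R.~Guo~\cite{Guo}, geometric intersection numbers of integrable adelic line bundles are the integrals of their curvature forms. Thus
$$G_\delta^r=\int_{S(\BC)}c_1(\ol G_\delta)^r,\qquad G_\delta^{r-1}\lambda=\int_{S(\BC)}c_1(\ol G_\delta)^{r-1}c_1(\ol\lambda).$$
Both integrands are nonnegative Laurent polynomials in $\delta$. Let $\delta^j$ be the lowest power that occurs in the first. Its coefficient is nonnegative and not identically zero, so $G_\delta^r\asymp\delta^j$ as $\delta\to0$. At each point $y$, the second integrand is at most $c(y)^{-1}$ times the first, so it contains no lower power of $\delta$. Hence there exists $c>0$ with $G_\delta^r>rc\,G_\delta^{r-1}\lambda$ for all small $\delta$.

By Siu's inequality for nef adelic line bundles~\cite[\S~5.2]{YZ}, the bundle $G_\delta-c\lambda$ is big. So some multiple has a nonzero section, and the height is bounded below away from its zeros~\cite[\S~5.3]{YZ}.
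\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-height}]
By \S~\ref{sec-bounded}, we may assume that $\hh\to\infty$. Then the variety $S$ of \S~\ref{sec-curv} has positive dimension. Define $\ol\lambda$ by the map from $S$ to the moduli space, so that $h_{\ol\lambda}(s)=\hh+O(1)$. Let $\ol H$ be the Fubini--Study bundle of an embedding of $S$, and put
$$\ol G_\delta=\ol R+\delta^{-1}\ol\Psi+\delta(K\ol\Gamma+\ol H),$$
with $K$ as in Lemma~\ref{lem-curv}. Then $c_1(\ol G_\delta)\geq\sigma+\delta c_1(\ol H)$. Every null vector of $\sigma$ is a null vector of $c_1(\ol\lambda)$, so Lemma~\ref{lem-transfer} applies. Since $s$ is generic, we obtain $h_{\ol G_\delta}(s)\geq c\hh-O(1)$ for each small $\delta$.

On the other hand, $s$ is rational over $\K_0$, so $Kh_{\ol\Gamma}(s)+h_{\ol H}(s)\leq K'\hh$ for a constant $K'$. By Proposition~\ref{prop-divide}, we have $h_{\ol G_\delta}(s)\leq\delta K'\hh+o(\hh)$. Taking $\delta<c/K'$ gives a contradiction, so~\eqref{eq-assume} is impossible.
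\end{proof}

\section{Applications to Inflection Points}\label{sec-app}

In this section, $C$ is a smooth projective curve of genus $g\geq2$. We embed it in its Jacobian by $p\mapsto p-p_0$, and we take $L=\mathscr O(\Theta+[-1]^*\Theta)$ for a theta divisor $\Theta$. Let $W_{g-2}\subset\on{Pic}^{g-2}(C)$ be the locus of effective classes. It has codimension $2$. By Poincar\'e's formula, all of the degrees that occur below are bounded in terms of $g$.

\subsection{Points of Weight at Least $2$}

\begin{theorem}\label{thm-twist}
There exist $c>0$, $N$, and $m_0$, depending only on $g$, with the following property. If $C$ and $\scL$ are defined over $\Qb$ and $\deg\scL=m+g-1$ with $m\geq m_0$, then at most $N$ points have weight at least $2$ for $\scL\otimes P$ for some $P\in\on{Pic}^0(C)$ with $\hn(P)\leq c\,m^2$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem-weight}, such a point $p$ satisfies one of the conditions
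\begin{align*}
P&=(m+1)(p-p_0)-w,& w&\in[\scL(-(m+1)p_0)]-W_{g-2},\\
P&=(m-1)(p-p_0)-w,& w&\in W_{g-2}-[\omega_C\otimes\scL^{-1}((m-1)p_0)].
\end{align*}
Apply Theorem~\ref{thm-main} to each of these two subvarieties.
\end{proof}

\begin{corollary}\label{cor-uniform}
Over any algebraically closed field of characteristic zero, a complete linear system on $C$ has at most $N(g)$ points of weight at least $2$. If it has degree $m+g-1\geq2g-1$, then it has at least $gm^2-g^2N(g)$ points of weight $1$.
\end{corollary}
\begin{proof}
For each genus and degree, the first assertion is a first-order statement about the field, so we may work over $\Qb$. For large degree, take $P$ trivial in Theorem~\ref{thm-twist}. For bounded degree, use the Pl\"ucker formula. The second assertion follows from the weight bound in Lemma~\ref{lem-weight}.
\end{proof}

\begin{example}
Curves of degree $n$ cut out a complete linear system on a smooth plane curve of degree $d\geq4$. For $n=1$ and $n=2$, its points of weight at least $2$ include the hyperflexes and septactic points counted in~\cite{PS}. By Corollary~\ref{cor-uniform}, the number of such points for arbitrary $n$ is bounded in terms of $d$ alone. Likewise, for every $n$, a curve of genus $g$ has at most $N(g)$ Weierstrass points of degree $n$ and weight at least $2$. If the curve is defined over a number field, each of these points therefore has degree at most $N(g)$ over that field.
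\end{example}

\subsection{Points of Weight $1$}

At a point $p$ of weight $1$, the osculating hyperplane cuts out a divisor $mp+D_p$ with $\deg D_p=g-1$. The full strength of Theorem~\ref{thm-main} shows that the points of $D_p$ are arithmetically complicated.

\begin{corollary}
There exist $c>0$, $N$, and $m_0$, depending only on $g$, with the following property. For $C$, $\scL$, and $m$ as in Theorem~\ref{thm-twist} and any $p_0\in C(\Qb)$, all but $N$ inflection points $p$ have weight $1$ and are such that $D_p$ consists of $g-1$ distinct points $q$, each satisfying $\hn(q-p_0)>c\,m^2$.
\end{corollary}
\begin{proof}
The classes of nonreduced effective divisors of degree $g-1$ form a closed set of dimension at most $g-2$ and of bounded degree. So Theorem~\ref{thm-main} bounds the number of $p$ for which $D_p$ is nonreduced. If $q\in D_p$, then $m(p-p_0)-w=p_0-q$ for some $w\in[\scL(-(m+1)p_0)]-W_{g-2}$, and we apply Theorem~\ref{thm-main} again.
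\end{proof}

\section{Summary of Open Problems}\label{sec-open}

We close with four questions that our methods leave unanswered.
\begin{itemize}
\item How fast does $N(g)$ grow? Our proof is not effective. The branch points of a hyperelliptic curve show that $N(g)\geq2g+2$.
\item Does Corollary~\ref{cor-uniform} have an analogue for the smooth points of the singular curves studied in~\cite{PS}? This calls for a version of Theorem~\ref{thm-main} for generalized Jacobians.
\item Can the curve $C$ in Theorem~\ref{thm-main} be replaced by a subvariety of higher dimension, away from a suitable anomalous locus? The computation in \S~\ref{sec-curv} uses the fact that $\dim C=1$.
\item Is the number of points that satisfy~\eqref{eq-main} for \emph{some} $m\geq m_0$ uniformly bounded?
\end{itemize}

\end{document}
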